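\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thm_nonumber}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\def\defn#1{\textbf{#1}}
\def\ip#1#2{\langle #1,\,#2\rangle}

\title{Fermi acceleration in Ulam's piecewise-linear model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A particle bounces between a fixed wall and a wall whose position is a periodic
piecewise-linear function of time. Ulam asked in 1961 whether such a particle
gains energy on average. We show that for his saw-tooth motion it does, for all
parameter values and almost all initial conditions. For an arbitrary non-constant
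piecewise-linear motion, almost every orbit is both unbounded and recurrent.

We write the dynamics as a chain of linear twists linked by strip maps, and prove
that a twist of constant sign forces invariant functions to be constant across
the strips. The same theorem shows that the triangle map of Casati and Prosen is
ergodic unless both of its parameters are rational, and determines when it is
weakly mixing.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:Introduction}

We investigate the long-time behaviour of area-preserving maps assembled from two
elementary operations. One is the shear $(x,v)\mapsto(x+\tau v,v)$, with $\tau>0$.
For the other, take a vertical strip and a vector $\mathbf{w}$ whose horizontal
component equals the width of the strip. Exactly one integer multiple of
$\mathbf{w}$ carries a given point into the strip, and finding it amounts to a
division with remainder. The resulting piecewise translation is a \defn{strip map}.

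Now arrange finitely many strips in a cycle, and pass from each to the next by a
shear followed by a strip map. The composition is discontinuous, so KAM theory
does not apply. Its derivative is unipotent, so there is no hyperbolicity either.
Horizontal segments are moved rigidly, and are cut whenever they meet the edge of
a strip.

We take the term `strip map' from Reeve-Black and Vivaldi \cite{RV}, who used a similar point of view for
rotations with round-off. They discard the uniform motion between strips, and are
left with a linear twist map perturbed by a succession of remainders. Their
experiments show resonances where the twist dies out, and a disordered phase
portrait, which they call pseudochaotic, where it survives. Strip maps also govern
polygonal outer billiards, but there the shear is absent. Unbounded outer billiard
orbits are known for special polygons \cite{Schwartz} and for generic centrally
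symmetric $C^1$ tables \cite{Sorrentino}.

In this paper we prove that a persistent twist does destroy phase space structure,
for chains of strip maps with a continuous phase space. We use this to solve two
problems not considered in \cite{RV}.

\subsection{The model}

A free particle moves between a wall at $0$ and a wall at $L(t)>0$. Collisions are
elastic: the velocity $v$ becomes $-v$ at the first wall and $2\dot L-v$ at the
second. Throughout, $L$ is continuous, periodic, piecewise-affine and
\emph{non-constant}. A period consists of $n$ \defn{legs} $[t_j,t_{j+1}]$, on each
of which $L$ is affine. With $j$ taken modulo $n$, we write
\begin{equation}\label{eq:parameters}
L_j=L(t_j)\qquad \tau_j=t_{j+1}-t_j\qquad
u_j=\frac{L_{j+1}-L_j}{\tau_j}\qquad
\kappa_j=\frac{\tau_j}{2L_jL_{j+1}}.
\end{equation}
We call $L$ \defn{commensurate} if all ratios $\kappa_i/\kappa_j$ are rational.

Ulam \cite{Ulam} proposed this system as a test of Fermi's mechanism for the
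acceleration of cosmic rays \cite{Fermi}. In his experiment the wall moved back and
forth at constant speed. This \defn{saw-tooth} motion has $n=2$ and $\tau_0=\tau_1$.
Hence $\kappa_0=\kappa_1$, and the motion is commensurate whatever its amplitude,
period and distance from the fixed wall. Ulam expected the velocity to become
large on average, but the computations did not confirm it.

For smooth wall motions his expectation is false, since invariant curves bound the
energy of every orbit \cite{Pustylnikov,LaederichLevi}. Zharnitsky
\cite{Zharnitsky} showed that unbounded orbits can occur once smoothness is
dropped. De Simoi and Dolgopyat analysed motions with one velocity jump, which have
an elliptic and a hyperbolic regime \cite{DD1}. For dispersing motions they used
hyperbolicity to prove ergodicity, so that almost every orbit is unbounded
\cite{DD2}. Piecewise-linear motions are parabolic, and fall outside these regimes.
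For the saw-tooth with resonant parameters, Dong and Zhou \cite{DongZhou} proved
that almost every orbit is recurrent. To our knowledge, Ulam's question about the
average has remained open.

Our second system is the map of the torus $\T^2=(\R/\Z)^2$ given by
\begin{equation}\label{eq:triangle}
T(x,y)=\bigl(x+y+h(x),\;y+h(x)\bigr),
\end{equation}
where $h$ is a step function. If $h$ takes the values $(\beta\pm\alpha)/2$ on the
two halves of the circle, this is the \defn{triangle map} of Casati and Prosen
\cite{CasatiProsen}, rescaled to period one. They introduced it as a model of chaos
without exponential instability. For irrational $\alpha$ and $\beta$, its
ergodicity has been supported by numerical and heuristic evidence
\cite{CasatiProsen,Horvat}. For rational parameters it reduces to a family of
interval exchanges, to which \cite{KMS} applies.

\subsection{Outline of the paper \& main results}

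In section \ref{sec:StripMaps} we reduce the motion of the particle, exactly and at
all energies, to a chain of strip maps. Each leg is conjugate to a linear twist map
with twist $\kappa_j>0$. In section \ref{sec:InvariantFunctions} we prove that the
invariant functions of such a chain are constant along horizontal lines
(theorem \ref{thm:rigidity}). Section \ref{sec:Asymptotics} draws the consequences.

\begin{thm_nonumber}[Theorems \ref{thm:unbounded}, \ref{thm:average} \& \ref{thm:recurrence}]
For every non-constant periodic piecewise-affine $L$, and Lebesgue almost every
initial condition,
$$
\limsup_{t\to\infty}|v(t)|=\infty \hskip 40pt \liminf_{t\to\infty}|v(t)|<\infty .
$$
If $L$ is commensurate, and in particular if it is a saw-tooth, then for almost
every initial condition and every $R$, the times at which $|v(t)|\leqslant R$ have
density zero. Consequently
$$
\lim_{t\to\infty}\frac1t\int_0^t |v(s)|\,ds=\infty .
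$$
The last two statements also hold for a dense $G_\delta$ set of motions with $n$ legs.
\end{thm_nonumber}

So Ulam's particle is accelerated on average, although it returns to bounded energy
infinitely often.

\begin{thm_nonumber}[Theorem \ref{thm:triangle}]
The triangle map is ergodic if and only if at least one of $\alpha,\beta$ is
irrational. It is weakly mixing if and only if $\alpha$ is irrational.
\end{thm_nonumber}

No Diophantine condition is involved. We obtain no rate of acceleration, we do not
prove the density statement for \emph{every} incommensurate $L$, and we do not
decide whether the triangle map is strongly mixing.

The proof of theorem \ref{thm:rigidity} rests on a positive commutator. Such
commutators are classical in spectral theory, and were applied to smooth parabolic
systems in \cite{Tiedra}. Ours is a Galilean counterpart of the Cauchy--Riemann
energy identities on flat surfaces due to Forni \cite{Forni} and to Forni and Moll
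\cite{ForniMoll}. We also recall, but have not been able to consult, recent
announcements by Forni and by OpenAI on the ergodicity of irrational Euclidean
billiards. That recollection prompted the plan of smoothing an invariant function
transversally, bounding its energy, and then showing that the energy vanishes. We
claim no priority for this plan. The argument below is complete, and uses only the
spectral theorem and standard ergodic theory \cite{Aaronson}.

\section{The strip maps}\label{sec:StripMaps}

\subsection{Unfolding}

We reflect the system in the fixed wall. The particle is then described by
$x\in[-L,L]$ and a velocity $v$; its physical position is $|x|$ and its physical
speed is $|v|$. A collision with the moving wall becomes the jump
\begin{equation}\label{eq:jump}
(\pm L,\;v)\longmapsto(\mp L,\;v\mp2\dot L).
\end{equation}
The passage to physical coordinates is two-to-one and locally area-preserving, so
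it suffices to study the unfolded system. Orbits which graze the moving wall, or
meet it at one of the times $t_j$, form a null set.

At time $t_j$ the phase space is the strip $\Sigma_j=[-L_j,L_j)\times\R$. On this
strip we define the \defn{action} $p=L_jv$.

\begin{proposition}\label{prop:leg}
The motion along the $j$th leg sends $(x,v)\in\Sigma_j$ to
\begin{equation}\label{eq:leg}
(x',v')=(x+\tau_jv,\;v)-2k\,(L_{j+1},\,u_j),
\end{equation}
where $k$ is the integer for which $(x',v')\in\Sigma_{j+1}$. During the leg the
velocity stays between $v$ and $v'$. In terms of the action,
\begin{equation}\label{eq:action}
x'\equiv x+2L_{j+1}\kappa_j\,p \pmod{2L_{j+1}} \hskip 40pt p'=p+u_j(x'-x).
\end{equation}
\end{proposition}

\begin{proof}
Let $\tilde x(t)=x+v(t-t_j)$, and let $k(t)$ be the integer nearest to
$\tilde x(t)/2L(t)$. The path with position $\tilde x(t)-2k(t)L(t)$ and velocity
$v-2k(t)u_j$ is a free motion in $[-L,L]$ with the jumps (\ref{eq:jump}). This gives
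(\ref{eq:leg}). As a quotient of affine functions, $\tilde x/L$ is monotone on the
leg, and hence so is the velocity.

The congruence in (\ref{eq:action}) holds because $\tau_jv=2L_{j+1}\kappa_jp$.
Finally, $2kL_{j+1}=x+\tau_jv-x'$, so that
$$
p'=L_{j+1}v-u_j(x+\tau_jv-x')=L_jv+u_j(x'-x),
$$
as required.
\end{proof}

In particular, the action changes by at most $C_1=2\max_j|u_j|\max_jL_j$ along a leg.

\subsection{A change of coordinates}

The increments in (\ref{eq:action}) depend on $p$ only through the numbers
$\kappa_jp$ modulo one, so the system has a compact version. To treat both at once,
we let $\Omega$ be one of the following groups. Each comes with homomorphisms
$\iota:\R\to\Omega$ and $\vartheta_j:\Omega\to\T$ such that
$\vartheta_j(\iota(p))=\kappa_jp$.
\begin{itemize}
\item In the \defn{physical model}, $\Omega=\R$ with Lebesgue measure, and $\iota$ is
the identity.
\item In the \defn{compact model}, $\iota(p)=(\kappa_0p,\dots,\kappa_{n-1}p)\in\T^n$,
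and $\Omega$ is the closure of $\iota(\R)$, with Haar probability measure. The maps
$\vartheta_j$ are the coordinates.
\end{itemize}
Let $M$ be the disjoint union of the strips $M_j=[-L_j,L_j)\times\Omega$, with the
measure $\mu$ given by $dx\,d\omega/2L_j$ on $M_j$. We define $T:M\to M$ by sending
$(x,\omega)\in M_j$ to the point $(x',\omega')\in M_{j+1}$ with
\begin{equation}\label{eq:T}
x'\equiv x+2L_{j+1}\vartheta_j(\omega)\pmod{2L_{j+1}}\hskip 40pt
\omega'=\omega+\iota\bigl(u_j(x'-x)\bigr).
\end{equation}

Each strip has two natural coordinate systems, adapted to the outgoing and to the
incoming leg. These are the measure-preserving bijections $c_j^\pm:M_j\to\T\times\Omega$,
$$
c_j^+(x,\omega)=\Bigl(\frac{x}{2L_j},\;\omega-\iota(u_jx)\Bigr)\hskip 30pt
c_j^-(x,\omega)=\Bigl(\frac{x}{2L_j},\;\omega-\iota(u_{j-1}x)\Bigr).
$$
We define two \defn{horizontal flows} $H_\pm^a$, $a\in\R$, on $M_j$. In the coordinates
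$c_j^+$, the map $H_+^a$ is the translation by $(a/2L_j,-\iota(u_ja))$. In the
coordinates $c_j^-$, the map $H_-^a$ is the translation by
$(a/2L_j,-\iota(u_{j-1}a))$. Both flows move $x$ at unit speed and keep $\omega$ fixed,
until an edge of the strip is reached. The \defn{vertical flow} on $M_j$ is
$V^s(x,\omega)=(x,\omega+\iota(L_js))$. In either coordinate system it is the
translation by $(0,\iota(L_js))$.

\begin{proposition}\label{prop:twist}
The map $c_{j+1}^-\circ T\circ(c_j^+)^{-1}$ is the linear twist
\begin{equation}\label{eq:twist}
(\theta,\sigma)\mapsto(\theta+\vartheta_j(\sigma),\;\sigma).
\end{equation}
Hence $T$ is a measure-preserving bijection. Furthermore, on $M_j$ we have
$$
H_-^a\circ T=T\circ H_+^a\hskip 40pt V^s\circ T=T\circ V^s\circ H_+^{-\tau_js}.
$$
\end{proposition}

\begin{proof}
By (\ref{eq:T}), the quantity $\sigma=\omega-\iota(u_jx)$ is conserved. Since
$L_{j+1}=L_j+u_j\tau_j$, we have
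\begin{equation}\label{eq:kappa}
\frac1{2L_{j+1}}+\kappa_ju_j=\frac1{2L_j}.
\end{equation}
Therefore $x'/2L_{j+1}\equiv x/2L_{j+1}+\kappa_ju_jx+\vartheta_j(\sigma)
=x/2L_j+\vartheta_j(\sigma)$, which is (\ref{eq:twist}).

The map (\ref{eq:twist}) is a group automorphism, so it conjugates translations to
translations. By (\ref{eq:kappa}), it sends $(a/2L_j,-\iota(u_ja))$ to
$(a/2L_{j+1},-\iota(u_ja))$, which gives the first relation. The map
$V^s\circ H_+^{-\tau_js}$ is the translation by $(-\tau_js/2L_j,\iota(L_{j+1}s))$.
This element is sent to $(0,\iota(L_{j+1}s))$, which gives the second.
\end{proof}

\section{The invariant functions}\label{sec:InvariantFunctions}

We isolate the properties that will be used. Let $M$ be a finite disjoint union of
strips $[x_0,x_1)\times\Omega$, where $\Omega$ is $\R$ or a torus, and let $\mu$ be a
positive multiple of $dx\,d\omega$ on each strip. For $z=(x,\omega)$, we write
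$$
d(z)=\min(x-x_0,\;x_1-x)
$$
for the distance to the edges. A \defn{twisted strip system} consists of a
measure-preserving bijection $T$ of $M$, and three measure-preserving flows
$V,H_+,H_-$, strongly continuous on $L^2(M)$, with the following properties.
\begin{enumerate}
\item[(S1)] The flow $V$ preserves each strip and the coordinate $x$. It commutes with
$H_+$ and with $H_-$.
\item[(S2)] If $|a|<d(x,\omega)$, then $H_\pm^a(x,\omega)=(x+a,\omega)$.
\item[(S3)] We have $H_-^a\circ T=T\circ H_+^a$ and
$V^s\circ T=T\circ V^s\circ H_+^{-\tau s}$. Here $\tau$ is a positive function, constant
on each strip and invariant under $H_+$.
\end{enumerate}
By proposition \ref{prop:twist}, both models of the previous section are of this type.

\begin{theorem}\label{thm:rigidity}
In a twisted strip system, let $f\in L^2(M)$ satisfy $f\circ T=\zeta f$, where $\zeta$
is a constant of modulus one. Suppose that for some $C_0$
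\begin{equation}\label{eq:edge}
\int_{\{d<\eps\}}|f|^2\,d\mu\leqslant C_0\,\eps\hskip 40pt \eps>0.
\end{equation}
Then $f$ is invariant under $H_+$ and $H_-$. In particular, on each strip $f$ agrees
almost everywhere with a function of $\omega$ alone.
\end{theorem}

If the two horizontal flows coincided, the theorem would follow from the commutator
identity below. The task is to show that their disagreement at the edges contributes
nothing.

\subsection{A positive commutator}

Let $U\varphi=\varphi\circ T$, and define self-adjoint operators $\xi_\pm$ and $\eta$ on
$L^2(M)$ by
$$
\varphi\circ H_\pm^a=e^{ia\xi_\pm}\varphi\hskip 40pt \varphi\circ V^s=e^{is\eta}\varphi.
$$
The operators $\xi_+$, $\eta$ and multiplication by $\tau$ commute, as do $\xi_-$ and
$\eta$. Property (S3) reads
\begin{equation}\label{eq:conjugation}
U\xi_-U^{-1}=\xi_+\hskip 40pt U\eta\,U^{-1}=\eta-\tau\xi_+.
\end{equation}
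Using the joint functional calculus, we put
$$
Q=\arctan\eta\hskip 25pt A_\pm=\xi_\pm Q\hskip 25pt
A'=UA_-U^{-1}=\xi_+\arctan(\eta-\tau\xi_+),
$$
and
\begin{equation}\label{eq:B}
B=\xi_+\bigl(\arctan\eta-\arctan(\eta-\tau\xi_+)\bigr).
\end{equation}
On the domain of $\xi_+$ we have
\begin{equation}\label{eq:Aprime}
B=A_+-A'\hskip 40pt \|A'\varphi\|\leqslant\frac\pi2\,\|\xi_+\varphi\|.
\end{equation}
The sign of the twist enters here. Since $\tau>0$, the function in (\ref{eq:B}) is
strictly positive unless $\xi_+=0$. Thus
\begin{equation}\label{eq:positive}
B\geqslant0\hskip 40pt \ker B=\ker\xi_+.
\end{equation}
We also note that $Q$ commutes with multiplication by any bounded function of $d$,
because $d$ is invariant under $V$.

\subsection{The cut-off}

We fix $\eps>0$ and an integer $N\geqslant1$, and define
$$
Z(r)=\{z\in M\,:\; d(T^iz)<r\ \text{ for some } |i|\leqslant N\}.
$$
The following function vanishes near the edges, and recovers slowly along orbits:
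\begin{equation}\label{eq:chi}
\chi(z)=\min\left\{1,\ \inf_{i\in\Z}\left(\frac{|i|}{N}
+\max\Bigl(0,\;\frac{d(T^iz)}{\eps}-2\Bigr)\right)\right\}.
\end{equation}

\begin{lemma}\label{lem:chi}
Let $|a|\leqslant\eps$, and let $H$ be either horizontal flow. Then:
\begin{enumerate}
\item[(a)] $|d\circ H^a-d|\leqslant|a|$, and $H^aZ(r)\subset Z(r+\eps)$ for all $r>0$;
\item[(b)] $\chi=0$ on $\{d\leqslant2\eps\}$, and $\chi=\chi\circ T=1$ outside $Z(3\eps)$;
\item[(c)] $|\chi\circ T-\chi|\leqslant1/N$;
\item[(d)] $|\chi\circ H^a-\chi|\leqslant|a|/\eps$, and the left-hand side vanishes
outside $Z(4\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If one of $d(z)$, $d(H^az)$ exceeds $|a|$, then by (S2) the two points lie in the same
strip and differ by $(a,0)$. This gives the first part of (a).

Let $z'=H^az$ and $i\in\Z$. We claim that
\begin{equation}\label{eq:shadow}
|d(T^iz')-d(T^iz)|\leqslant|a|,
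\end{equation}
provided that $d(T^lz)>\eps$ for every $l\neq i$ between $0$ and $i$, including $l=0$.
Indeed, $H_+^a$ and $H_-^a$ agree at these points $T^lz$. We may therefore apply
$T\circ H_+^a=H_-^a\circ T$ at each forward step, and
$T^{-1}\circ H_-^a=H_+^a\circ T^{-1}$ at each backward step. By induction, $T^iz'$ is the
image of $T^iz$ under $H_+^a$ or $H_-^a$, and (\ref{eq:shadow}) follows.

In particular, $z\notin Z(r+\eps)$ implies $H^az\notin Z(r)$. Replacing $a$ by $-a$
completes the proof of (a). Statements (b) and (c) are immediate from (\ref{eq:chi}).

For (d), fix $i$. If the proviso of (\ref{eq:shadow}) holds, then the $i$th term in
(\ref{eq:chi}) changes by at most $|a|/\eps$ when $z$ is replaced by $z'$. Otherwise, let
$l$ be the first index on the way from $0$ to $i$ with $d(T^lz)\leqslant\eps$. Then
(\ref{eq:shadow}) holds at $l$, so $d(T^lz')\leqslant2\eps$ and
$\chi(z')\leqslant|l|/N\leqslant|i|/N$. In both cases $\chi(z')$ exceeds the $i$th term for
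$z$ by at most $|a|/\eps$. Hence $\chi(z')\leqslant\chi(z)+|a|/\eps$, and the reverse
inequality follows by symmetry. The last assertion follows from (a) and (b).
\end{proof}

\subsection{Two regularisations}

Let $f$ be as in theorem \ref{thm:rigidity}. In the rest of this section, $C$ denotes
constants independent of $\eps$. We choose a smooth even probability density $\rho$
supported in $[-1,1]$, with Fourier transform $\hat\rho$, and average along each
horizontal flow:
$$
f_\pm=\int\rho(a)\,f\circ H_\pm^{\eps a}\,da=\hat\rho(\eps\xi_\pm)f
\hskip 40pt
\xi_\pm f_\pm=\frac i\eps\int\rho'(a)\,f\circ H_\pm^{\eps a}\,da.
$$
From (S2) and (\ref{eq:conjugation}) we obtain
\begin{equation}\label{eq:agree}
f_+=f_-\ \text{ and }\ \xi_+f_+=\xi_-f_-\ \text{ on }\{d>\eps\},\hskip 40pt Uf_-=\zeta f_+.
\end{equation}
The function $s\hat\rho(s)$ is bounded, continuous and zero at the origin. So, by the
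spectral theorem and dominated convergence,
$$
\delta=\delta(\eps):=\max\bigl(\eps,\;\eps\|\xi_+f_+\|\bigr)\to0\hskip 40pt \eps\to0.
$$
We take $\eps$ so small that $\delta\leqslant1$, and choose
$$
N=\lceil\delta/\eps\rceil,\hskip 20pt\text{so that}\hskip 20pt
\delta\leqslant N\eps\leqslant2\delta.
$$
With $\chi$ as in (\ref{eq:chi}), our second regularisation and its defect of invariance are
$$
g=\chi f_+=\chi f_-\hskip 40pt w=Ug-\zeta g.
$$

\begin{lemma}\label{lem:g}
The function $g$ lies in the domains of $\xi_+$ and $\xi_-$, and $\xi_+g=\xi_-g$. Moreover,
$g\to f$ in $L^2(M)$ as $\eps\to0$, and
$$
\|w\|\leqslant\frac{C\eps}{\sqrt\delta}\hskip 40pt
\|\xi_+g\|\leqslant\frac{C\sqrt\delta}{\eps}.
$$
\end{lemma}

\begin{proof}
Since $|f|$ and $\mu$ are invariant under $T$, condition (\ref{eq:edge}) gives
$\int_{Z(5\eps)}|f|^2\,d\mu\leqslant5C_0(2N+1)\eps$. By Minkowski's inequality and
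lemma \ref{lem:chi}(a),
\begin{equation}\label{eq:mass}
\|f_+\one_{Z(4\eps)}\|\leqslant\|f\one_{Z(5\eps)}\|\leqslant C\sqrt\delta.
\end{equation}
Hence $\|g-f\|\leqslant\|f_+-f\|+C\sqrt\delta$, which tends to zero.

By (\ref{eq:agree}),
$$
w=(\chi\circ T)\,Uf_--\zeta\chi f_+=\zeta\,(\chi\circ T-\chi)\,f_+.
$$
Parts (b) and (c) of lemma \ref{lem:chi}, together with (\ref{eq:mass}), give
$\|w\|\leqslant C\sqrt\delta/N\leqslant C\eps/\sqrt\delta$.

For $|a|\leqslant\eps$ we write
$$
g\circ H_+^a-g=(\chi\circ H_+^a)(f_+\circ H_+^a-f_+)+(\chi\circ H_+^a-\chi)f_+.
$$
By lemma \ref{lem:chi}(d) and (\ref{eq:mass}), this has norm at most
$|a|(\delta+C\sqrt\delta)/\eps$. So $g$ lies in the domain of $\xi_+$, with the stated bound.

Finally, $g\circ H_+^a=g\circ H_-^a$ for $|a|\leqslant\eps$. Indeed, on $\{d>\eps\}$ the two
flows agree, and on $\{d\leqslant\eps\}$ both sides vanish, by parts (a) and (b) of
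lemma \ref{lem:chi}. Differentiating at $a=0$ gives $\xi_+g=\xi_-g$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:rigidity}]
We apply (\ref{eq:Aprime}) twice.

First we pair $g$ with itself. Since $\xi_+g=\xi_-g$,
$$
\ip{A_+g}{g}=\ip{A_-g}{g}=\ip{A'Ug}{Ug}.
$$
Subtracting $\ip{A'g}{g}$, and using $Ug=\zeta g+w$ and the symmetry of $A'$, we find
$$
\ip{Bg}{g}=\ip{A'Ug}{w}+\ip{w}{\zeta A'g}.
$$
By (\ref{eq:conjugation}), $\|\xi_+Ug\|=\|\xi_-g\|=\|\xi_+g\|$. So (\ref{eq:Aprime}) and
lemma \ref{lem:g} give
\begin{equation}\label{eq:bounded}
\|B^{1/2}g\|^2\leqslant\pi\,\|\xi_+g\|\,\|w\|\leqslant C.
\end{equation}
Now $g\to f$, and $B^{1/2}$ is self-adjoint. Hence (\ref{eq:bounded}) implies that $f$ lies in
the domain of $B^{1/2}$, and that $B^{1/2}g\to B^{1/2}f$ \emph{weakly} as $\eps\to0$. Because $B$
commutes with $\xi_+$, it follows also that
$$
B^{1/2}f_+=\hat\rho(\eps\xi_+)B^{1/2}f\to B^{1/2}f
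$$
\emph{in norm}. Therefore
\begin{equation}\label{eq:limit}
\ip{Bf_+}{g}=\ip{B^{1/2}f_+}{B^{1/2}g}\to\|B^{1/2}f\|^2.
\end{equation}

Next we estimate this mixed pairing directly. The function $g$ vanishes on
$\{d\leqslant2\eps\}$, and hence so does $Qg$. By (\ref{eq:agree}),
$$
\ip{A_+f_+}{g}=\ip{\xi_+f_+}{Qg}=\ip{\xi_-f_-}{Qg}=\ip{A_-f_-}{g}
=\ip{A'Uf_-}{Ug}=\ip{\zeta A'f_+}{\zeta g+w}.
$$
Subtracting $\ip{A'f_+}{g}$ leaves $\ip{Bf_+}{g}=\ip{\zeta A'f_+}{w}$. No derivative of the
cut-off appears here, and so
$$
|\ip{Bf_+}{g}|\leqslant\frac\pi2\,\|\xi_+f_+\|\,\|w\|
\leqslant\frac\pi2\cdot\frac\delta\eps\cdot\frac{C\eps}{\sqrt\delta}\to0.
$$
Comparison with (\ref{eq:limit}) shows that $B^{1/2}f=0$. By (\ref{eq:positive}), $\xi_+f=0$,
and then $\xi_-f=U^{-1}\xi_+Uf=0$. Thus $f$ is invariant under both horizontal flows, and the
last assertion follows from (S2).
\end{proof}

\section{The asymptotic dynamics}\label{sec:Asymptotics}

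We return to the bouncing particle. Unless stated otherwise, $M$ and $T$ refer to the
physical model, with coordinates $(x,p)$. Invariance of sets is understood modulo null sets.

\subsection{Acceleration}

\begin{proposition}\label{prop:thin}
Let $E\subset M$ be an invariant set whose intersections with vertical lines have uniformly
bounded length. Then $\mu(E)=0$.
\end{proposition}

\begin{proof}
The function $\one_E$ lies in $L^2(M)$ and satisfies (\ref{eq:edge}). By
theorem \ref{thm:rigidity}, $E$ is invariant under $H_+$. Since $L$ is not constant, there is
a leg with $u_j\neq0$. On $M_j$, the map $H_+^{2L_j}$ is the non-trivial translation
$p\mapsto p-2u_jL_j$. A set of finite measure invariant under such a translation is null, so
$\mu(E\cap M_j)=0$. As $T$ permutes the strips cyclically, $\mu(E)=0$.
\end{proof}

\begin{theorem}\label{thm:unbounded}
For every $L$, almost every orbit satisfies $\limsup_{t\to\infty}|v(t)|=\infty$.
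\end{theorem}

\begin{proof}
Let $E_R$ be the set of $z$ such that $|p(T^iz)|\leqslant R$ for all $i\geqslant0$. It has
finite measure and $TE_R\subset E_R$, so it is invariant. By proposition \ref{prop:thin} it is
null. Every orbit with bounded velocity starts in one of the sets $E_R$, $R\in\mathbb N$.
\end{proof}

We now turn to Ulam's question. The motions with $n$ legs are parametrised by the open set of
$(\tau_j,L_j)\in(0,\infty)^{2n}$ for which the $L_j$ are not all equal.

\begin{theorem}\label{thm:average}
The motions for which $T$ has no invariant set of finite positive measure form a dense
$G_\delta$ set, which contains every commensurate motion. For each such motion, almost every
orbit spends a set of times of density zero in $\{|v|\leqslant R\}$, for every $R$. In
particular, the time averages of $|v|$ and of $v^2$ tend to infinity.
\end{theorem}

\begin{proof}
Suppose that $L$ is commensurate, and choose $P>0$ such that every $\kappa_jP$ is an integer.
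By (\ref{eq:action}), the translation $S(x,p)=(x,p+P)$ commutes with $T$. Let $E$ be an
invariant set of finite measure, and put
$$
\nu(z)=\#\{m\in\Z\,:\;S^mz\in E\}.
$$
This function is invariant under $S$ and $T$. It is finite almost everywhere, because its
integral over $\{0\leqslant p<P\}$ equals $\mu(E)$. For each $k$, the set
$E\cap\{\nu\leqslant k\}$ is invariant, and meets every vertical line in length at most $kP$.
By proposition \ref{prop:thin} it is null, and therefore so is $E$.

Next, let $\varphi_R$ be the indicator function of $\{|p|\leqslant R\}$, and let
$$
\varphi_{R,m}=\frac1m\sum_{i=0}^{m-1}\varphi_R\circ T^i.
$$
As $m\to\infty$, these averages converge in $L^2$ and almost everywhere to the projection of
$\varphi_R$ onto the invariant functions. The norm of this projection is
$\inf_m\|\varphi_{R,m}\|$. The projections vanish for all $R\in\mathbb N$ precisely when there
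is no invariant set of finite positive measure.

In the coordinates $(x/2L_j,\,p)$, the space $(M,\mu)$ does not depend on the parameters. At
almost every point, the first $m$ iterates avoid the edges and the lines $|p|=R$. At such a
point $\varphi_{R,m}$ is locally constant as a function of the parameters. It is also bounded
by one and supported in $\{|p|\leqslant R+C_1m\}$. Hence $\|\varphi_{R,m}\|$ depends continuously
on the parameters, and the condition that $\inf_m\|\varphi_{R,m}\|=0$ for all $R\in\mathbb N$
defines a $G_\delta$ set. This set is dense, since motions with rational $\tau_j$ and $L_j$ are
commensurate.

For a motion in this set, $\varphi_{R,m}\to0$ almost everywhere, for every $R$. By
proposition \ref{prop:leg}, if $|v(t)|\leqslant R$ at some time during a leg, then
$|p|\leqslant R\max_jL_j+C_1$ at the start of that leg. Along almost every orbit such legs have
density zero, and hence so do such times.
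\end{proof}

\subsection{Recurrence}

We apply theorem \ref{thm:rigidity} to the compact model to show that the action has no drift.
A flux estimate, in the spirit of \cite{Dolgopyat}, then transfers this to the physical model.

We mark objects of the compact model with a hat. On $\hat M_j$ let
$\Delta(z)=u_j\bigl(x(\hat Tz)-x(z)\bigr)$, and put
$$
\Delta_m=\sum_{i=0}^{m-1}\Delta\circ\hat T^i.
$$
By (\ref{eq:action}), the change of action of the physical point $(x,p)$ after $m$ legs is
$\Delta_m(x,\iota(p))$.

\begin{proposition}\label{prop:drift}
We have $\int_{\hat M}|\Delta_m|\,d\hat\mu=o(m)$ as $m\to\infty$.
\end{proposition}

\begin{proof}
A bounded $\hat T$-invariant function $f$ satisfies (\ref{eq:edge}), because $\Omega$ has finite
measure. By theorem \ref{thm:rigidity}, it is independent of $x$ on each strip. The strips are
symmetric about $x=0$, so
$$
\int_{\hat M}\Delta f\,d\hat\mu=\sum_ju_j\left(\int_{\hat M_{j+1}}xf\,d\hat\mu
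-\int_{\hat M_j}xf\,d\hat\mu\right)=0.
$$
Thus $\Delta$ has zero conditional expectation with respect to the invariant sets. The result
follows from the ergodic theorem in $L^1$.
\end{proof}

\begin{theorem}\label{thm:recurrence}
For every $L$, the map $T$ is conservative. In particular, almost every orbit satisfies
$\liminf_{t\to\infty}|v(t)|<\infty$.
\end{theorem}

\begin{proof}
Fix $m$, and consider the function
$$
G(\omega)=\sum_j\frac1{2L_j}\int_{-L_j}^{L_j}|\Delta_m(x,\omega)|\,dx,
$$
where the $j$th integral is taken in $\hat M_j$. By (S2) and (S3), $\hat T$ maps a horizontal
segment isometrically onto finitely many horizontal segments. So, for given $\omega$, only
finitely many $x$ have one of their first $m$ iterates on an edge. At all other $x$, the bounded
function $\Delta_m$ is continuous at $(x,\omega)$. Hence $G$ is continuous. The dense
one-parameter subgroup $\iota(\R)$ is equidistributed in $\Omega$, so
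\begin{equation}\label{eq:equidistribution}
\lim_{R\to\infty}\frac1{2R}\int_{-R}^RG(\iota(p))\,dp=\int_{\hat M}|\Delta_m|\,d\hat\mu.
\end{equation}

Let $W\subset\{|p|\leqslant R_0\}$ be a measurable set whose iterates are pairwise disjoint. We
must show that $\mu(W)=0$. For every $R$ we have
$$
\sum_{i\geqslant0}\mu\bigl(T^iW\cap\{|p|\leqslant R\}\bigr)<\infty,
$$
so $|p(T^iz)|\to\infty$ for almost every $z\in W$. Put $\psi=\min(|p|,R)$. For such $z$, the
following sum telescopes:
$$
\sum_{i\geqslant0}\bigl(\psi(T^{i+m}z)-\psi(T^iz)\bigr)
=mR-\sum_{i=0}^{m-1}\psi(T^iz)\geqslant m(R-R_0-C_1m).
$$
We integrate over $W$ and use the disjointness of its iterates. The function
$\psi\circ T^m-\psi$ is bounded in modulus by $|\Delta_m(x,\iota(p))|$, and vanishes for
$|p|>R+C_1m$. Therefore
$$
m(R-R_0-C_1m)\,\mu(W)\leqslant\int_M|\psi\circ T^m-\psi|\,d\mu
\leqslant\int_{-R-C_1m}^{R+C_1m}G(\iota(p))\,dp.
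$$
Dividing by $mR$ and letting $R\to\infty$, we obtain from (\ref{eq:equidistribution})
$$
\mu(W)\leqslant\frac2m\int_{\hat M}|\Delta_m|\,d\hat\mu.
$$
By proposition \ref{prop:drift}, $\mu(W)=0$. Hence $T$ is conservative, and almost every point of
$\{|p|\leqslant R_0\}$ returns to that set infinitely often.
\end{proof}

\subsection{The triangle map}

Finally, let $T$ be the map (\ref{eq:triangle}). We partition $[0,1)$ into finitely many
half-open intervals, on which $h$ takes the values $h_1,\dots,h_r$.

\begin{theorem}\label{thm:triangle}
The eigenfunctions of $T$ in $L^2(\T^2)$ with eigenvalue $\zeta$ form the closed span of those
characters $e^{2\pi iky}$, $k\in\Z$, for which $e^{2\pi ikh_l}=\zeta$ for every $l$. Consequently,
$T$ is ergodic if and only if some $h_l$ is irrational, and weakly mixing if and only if some
difference $h_l-h_{l'}$ is irrational.
\end{theorem}

\begin{proof}
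The intervals of the partition divide $\T^2$ into strips, with $\Omega=\T$. The map $T$ is the
kick $K(x,y)=(x,y+h(x))$ followed by the shear $(x,y)\mapsto(x+y,y)$. We put
$$
V^s(x,y)=(x,y+s)\hskip 25pt H_-^a(x,y)=(x+a,y)\hskip 25pt H_+^a=K^{-1}\circ H_-^a\circ K.
$$
The kick commutes with $V$ and is a translation on each strip, which gives (S1) and (S2). The shear
commutes with $H_-$ and conjugates $V^s\circ H_-^{-s}$ to $V^s$, which gives (S3) with $\tau=1$.

Let $f\circ T=\zeta f$, with $f\neq0$ in $L^2$. Then $|\zeta|=1$ and $|f|$ is invariant. So each
truncation $f\one_{\{|f|\leqslant R\}}$ satisfies the same equation. Being bounded, it also satisfies
(\ref{eq:edge}). By theorem \ref{thm:rigidity}, the truncations are invariant under $H_-$, and hence
$f$ is a function of $y$ alone. The eigenvalue equation becomes
$$
f(y+h_l)=\zeta f(y)\hskip 40pt l=1,\dots,r,
$$
and comparison of Fourier coefficients gives the first assertion.

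It follows that a non-constant invariant function exists exactly when some $k\neq0$ makes every
$kh_l$ an integer. A non-constant eigenfunction exists exactly when some $k\neq0$ makes every
$k(h_l-h_{l'})$ an integer.
\end{proof}

The values $h_{1,2}=(\beta\pm\alpha)/2$ give the result on the triangle map stated in the
introduction.

\end{document}
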